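\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\Hnr}{\mathrm{H}^3_{\mathrm{nr}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\Aut}{\mathsf{Aut}}
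\newcommand{\Gal}{\mathrm{Gal}}

\title{Noether's problem for congruence quotients from the Freed--Quinn line bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Noether's problem asks whether the field of invariants of a finite group is rational. We show that the answer over $\C$ is negative for the reduction modulo $p^n$ of any compact $p$-adic matrix group that is not virtually solvable, once $n$ is large. This covers $\GL_m(\Z/p^n)$ and $\SL_m(\Z/p^n)$ for $m\ge2$, and $\Sp_{2g}(\Z/p^n)$, at every prime. For $2\times2$ matrices and $p\ge5$, every $n\ge3$ suffices. The obstruction is a $p$-adic Chern--Simons class whose Freed--Quinn line bundle is trivial.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a finite group $G$, let $\C(G)$ be the field of $G$-invariant rational functions on the regular representation. Noether's problem over $\C$ asks whether $\C(G)$ is purely transcendental. To our knowledge it has been open for the classical groups over $\Z/p^n$ with $n$ large, beginning with $\SL_2(\Z/p^n)$. This paper answers it in the negative for these groups, using a $p$-adic Chern--Simons class.

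A 3-cocycle $\alpha\in Z^3(G;\Q/\Z)$ determines a 2-group $\cG$ extending $G$. Berwick-Evans, Cliff and Murray \cite{BCM} identify the fiber of the Freed--Quinn line bundle \cite{FQ} at a $G$-bundle on a surface with the line associated to the torsor of isomorphism classes of its lifts to $\cG$. The automorphisms of the $G$-bundle act on this torsor through a character. If all of these characters vanish, then $\alpha$ defines an element of the unramified cohomology group
\[
\Hnr(G):=\Hnr(\C(G)/\C;\Q/\Z),
\]
which is zero whenever $\C(G)$ is rational. We construct such cocycles on congruence quotients, and we show that their order is too large for the resulting element to vanish.

\begin{thm}\label{thm:main}
Fix a prime $p$ and an integer $m\ge2$. There is an $\epsilon>0$ with the following property. Let $\Gamma\subset\GL_m(\Z_p)$ be a closed subgroup that is not virtually solvable, and let $G_n$ be its image in $\GL_m(\Z/p^n)$. For all sufficiently large $n$, the group $\Hnr(G_n)$ contains an element of order at least $p^{\epsilon n}$. In particular $\C(G_n)$ is not retract rational, and hence neither stably rational nor rational.
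\end{thm}

\begin{rmk}
Some hypothesis on $\Gamma$ is needed, since $\C(G)$ is rational for abelian $G$. Our proof gives no explicit value for $\epsilon$ or for the threshold on $n$.
\end{rmk}

For the congruence quotients of the modular group, we compute with the characters directly and obtain explicit constants.

\begin{thm}\label{thm:modular}
Let $p\ge5$ be prime, and suppose that $p^n$ exactly divides $N$, with $n\ge3$. Let $G$ be one of
\[
\SL_2(\Z/N),\qquad \GL_2(\Z/N),\qquad \PSL_2(\Z/N),\qquad \PGL_2(\Z/N).
\]
Then $\Hnr(G)$ contains an element of order $p^{\lceil n/2\rceil-1}$, so $\C(G)$ is not retract rational.
\end{thm}

The threshold is sharp for this obstruction: the $p$-primary part of $\Hnr(\SL_2(\Z/p^n))$ vanishes for $n\le2$, see Remark~\ref{rmk:sharp}.

\begin{cor}
Let $\mathbf G$ be a Chevalley group scheme of positive semisimple rank, and let $p$ be a prime. If $N$ is divisible by a sufficiently large power of $p$, then $\mathbf G(\Z/N)$ has no generic polynomial over any number field.
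\end{cor}

\begin{proof}
Choose a closed embedding $\mathbf G\subset\GL_m$. By smoothness, $\mathbf G(\Z/p^n)$ is the reduction of $\mathbf G(\Z_p)$, so Theorem~\ref{thm:main} applies. If $p^n$ exactly divides $N$, this group is a direct factor of $\mathbf G(\Z/N)$, and so $\Hnr(\mathbf G(\Z/N))\ne0$. A generic polynomial over a subfield of $\C$ would make $\C(\mathbf G(\Z/N))$ retract rational \cite[Chapter~5]{JLY}.
\end{proof}

\subsection{The main ingredients}
We begin with the invariant of Colliot-Th\'el\`ene and Ojanguren \cite{CTO}.

\begin{defn}
For a finitely generated field $L/\C$, a class in $\rmH^3(L;\Q/\Z)$ is \emph{unramified} if its residue vanishes at every discrete valuation of $L$ that is trivial on $\C$.
\end{defn}

Unramified classes vanish when $L$ is retract rational \cite{Merkurjev}. The generic $G$-torsor gives a homomorphism
\begin{equation}\label{eq:generic}
\rmH^3(G;\Q/\Z)\longrightarrow\rmH^3(\C(G);\Q/\Z),
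\end{equation}
and elements of its kernel are called \emph{negligible}. We need a class that has unramified image and is not negligible. The proof of Theorem~\ref{thm:main} compares three orders of magnitude, each up to a bounded factor.
\begin{enumerate}
\item Negligible classes on $G_n$ have $p$-part of order at most $p^n$.
\item The Chern--Simons form gives a class of order $p^{2n}$ on $G_n$.
\item The multiples of this class of order at most $p^{(1+\epsilon)n}$ have trivial Freed--Quinn characters.
\end{enumerate}
The gap between (1) and (3) is the obstruction.

\subsection{Unramified classes and earlier counterexamples}
The first counterexamples to Noether's problem over $\C$ were $p$-groups, found by Saltman \cite{Saltman84} and Bogomolov \cite{Bogomolov}. They are detected by the unramified Brauer group, which is a subgroup of $\rmH^2(G;\Q/\Z)$. Kunyavski\u\i\ \cite{Kunyavskii} showed that this invariant vanishes for finite simple groups, and for quasisimple groups apart from certain covers of $\PSL_3(\F_4)$. It cannot detect Theorem~\ref{thm:modular}, because $\SL_2(\Z/N)$ has trivial Schur multiplier for odd $N$ \cite{Beyl}.

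The closest earlier work concerns degree three. Building on Saltman \cite{Saltman95}, Peyre \cite{Peyre} described the unramified and the negligible classes in group-theoretic terms. He used this to find groups of order $p^{12}$ with trivial unramified Brauer group and $\Hnr\neq0$. Hoshi, Kang and Yamasaki lowered the order to $p^9$ \cite{HKY1}, and treated the groups of order $p^5$ for $p=3,5,7$ by computer \cite{HKY2}. Proposition~\ref{prop:unramified} below is Peyre's residue criterion, restated in terms of Freed--Quinn characters. The restatement turns residues into Chern--Simons invariants of one fixed 3-manifold, and these can be estimated analytically. The examples we obtain are of a different kind from the earlier ones: for $p\ge5$ they include perfect groups with trivial Schur multiplier, and the exponent of $\Hnr$ is unbounded within each family.

\subsection{The geometry of almost flat connections}
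A $G_n$-bundle on a triangulated space can be lifted to a $p$-adic connection whose curvature is divisible by roughly $p^n$. The Chern--Simons form of this connection is then closed modulo roughly $p^{2n}$, which explains (2). For flat connections this construction is Karoubi's $p$-adic regulator, see \cite{Tamme}, and the use of forms on simplices goes back to Dupont \cite{Dupont}.

On a closed 3-manifold, the Chern--Simons functional is an analytic function whose gradient is the curvature. By a $p$-adic form of the gradient inequality of \L ojasiewicz, its value at an almost flat connection agrees with one of finitely many critical values modulo $p^{(1+\epsilon)n}$. On $\Sigma\times S^1$, these values are the values of the Freed--Quinn characters. A character with boundedly many values has bounded order, which gives (3).

\section{Background on 2-group bundles and unramified classes}

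Throughout this section $G$ is a finite group and $\alpha\in Z^3(G;\Q/\Z)$ is a normalized cocycle. We write cochains additively.

\subsection{The torsor of lifts}
Let $\Sigma$ be a closed connected oriented surface of positive genus, and let $\rho\colon\pi_1\Sigma\to G$ be a homomorphism. A lift of $\rho$ to the 2-group $\cG$ is a 2-cochain $\gamma$ on $\pi_1\Sigma$ with $d\gamma=\rho^*\alpha$. Two lifts are isomorphic when they differ by a coboundary. The isomorphism classes form a torsor under $\rmH^2(\Sigma;\Q/\Z)=\Q/\Z$.

The centralizer $\Aut(\rho)$ of the image of $\rho$ acts on this torsor. By \cite[\S3.1]{BCM}, an element $g$ acts by $\gamma\mapsto\gamma-\rho^*\theta_g$, where
\begin{equation}\label{eq:theta}
\theta_g(x,y)=\alpha(g,x,y)-\alpha(x,g,y)+\alpha(x,y,g)
\end{equation}
is a 2-cocycle on the centralizer $Z_G(g)$.

\begin{defn}
The \emph{Freed--Quinn character} of $\rho$ is the function
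\[
\chi_\rho\colon\Aut(\rho)\to\Q/\Z,\qquad \chi_\rho(g)=\langle\theta_g,\rho_*[\Sigma]\rangle .
\]
We call $\alpha$ \emph{Freed--Quinn trivial} if $\chi_\rho=0$ for all $\Sigma$ and $\rho$.
\end{defn}

Thus $\alpha$ is Freed--Quinn trivial when every automorphism of a $G$-bundle on a surface lifts to the $\cG$-bundles above it. By \cite[Theorem~1.1]{BCM}, this says that the Freed--Quinn line bundle is trivializable if one forgets the mapping class group action. The property depends only on the class of $\alpha$, and it is preserved by pullback along homomorphisms.

\begin{lem}\label{lem:product}
The function $\chi_\rho$ is a homomorphism. The value $\chi_\rho(g)$ is the pairing of $\alpha$ with the fundamental class of $S^1\times\Sigma$, mapped to $BG$ by $g$ and $\rho$.
\end{lem}

\begin{proof}
The shuffle product of $[g]$ with a bar chain $[x|y]$ is $[g|x|y]-[x|g|y]+[x|y|g]$. Hence $\chi_\rho(g)$ is the pairing of $\alpha$ with the image of $[g]\otimes[\Sigma]$ under the cross product
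$\rmH_1(\Aut(\rho))\otimes\rmH_2(\pi_1\Sigma)\to\rmH_3(G)$. Both statements follow.
\end{proof}

Every class in $\rmH_2(Z_G(g);\Z)$ is represented by a surface, and $\rmH^2(-;\Q/\Z)$ is dual to $\rmH_2(-;\Z)$. So $\alpha$ is Freed--Quinn trivial if and only if
\begin{equation}\label{eq:thetazero}
[\theta_g]=0\in\rmH^2(Z_G(g);\Q/\Z)\qquad\text{for all }g\in G.
\end{equation}
For groups of bounded rank, one surface is enough.

\begin{lem}\label{lem:genus}
Suppose that $G$ is a $p$-group, and that each of its subgroups can be generated by $h\ge1$ elements. If $\chi_\rho=0$ for all $\rho$ on the surface of genus $h$, then $\alpha$ is Freed--Quinn trivial.
\end{lem}

\begin{proof}
Let $C=Z_G(g)$, and let $\tilde C\to C$ be a Schur cover. Its kernel $\rmH_2(C;\Z)$ is central and lies in $[\tilde C,\tilde C]$, so the $p$-group $\tilde C$ is generated by $h$ elements. In a nilpotent group with $h$ generators, each element of the derived subgroup is a product of $h$ commutators \cite[Lemma~1.23]{DDMS}. By Hopf's formula, each class in $\rmH_2(C;\Z)$ is therefore represented by a surface of genus $h$. This gives \eqref{eq:thetazero}.
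\end{proof}

\subsection{Unramified classes}

\begin{prop}[{compare \cite{Peyre}}]\label{prop:unramified}
If $\alpha$ is Freed--Quinn trivial, then its image under \eqref{eq:generic} is unramified.
\end{prop}

\begin{proof}
The completion of $\C(G)$ at a discrete valuation trivial on $\C$ has the form $\kappa((t))$ with $\C\subset\kappa$. Its absolute Galois group is $\hat\Z\times\Gal_\kappa$. The generic torsor restricts to a homomorphism from this group to $G$, given by an element $g\in G$ and a homomorphism $\phi\colon\Gal_\kappa\to Z_G(g)$. The residue is the slant product with the generator of $\hat\Z$. By the shuffle formula, it equals $\pm\phi^*[\theta_g]$, which vanishes by \eqref{eq:thetazero}.
\end{proof}

We also use two standard functorialities. First, the corestriction from a subgroup of a class with unramified image again has unramified image. Indeed, for a finite extension of fields, the residue of a corestriction is the sum of the corestrictions of the residues. Second, a negligible class vanishes on every $G$-torsor over a field containing $\C$, so its pullback along any homomorphism is negligible.

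\subsection{Negligible classes}
The next bound uses the Galois action on Chern classes, as in Eckmann--Mislin \cite{EM}.

\begin{prop}\label{prop:negligible}
Let $\ell$ be a positive integer such that $g^\ell$ is conjugate to $g$ for every $g\in G$. Then $\ell^2-1$ annihilates all negligible classes. In particular, they are annihilated by $4e$, where $e$ is the exponent of $G$.
\end{prop}

\begin{proof}
By a theorem of Peyre \cite{Peyre}, the kernel of \eqref{eq:generic} is isomorphic to the Chow group $\mathrm{CH}^2(BG)$. By Totaro \cite[\S3]{Totaro}, this group is generated by Chern classes of complex representations, that is, by the classes $c_2(V)$ and $c_1(V)c_1(W)$.

The hypothesis says that the Adams operation $\psi^\ell$ is the identity on the representation ring. The splitting principle gives $c_i(\psi^\ell V)=\ell^ic_i(V)$. Hence $\ell^2-1$ annihilates each generator. Taking $\ell=1+e$ and $\ell=1+2e$ gives the annihilators $e(e+2)$ and $4e(e+1)$, and therefore $4e$.
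\end{proof}

\section{Constructing a 3-cocycle from almost flat connections}\label{sec:construct}

Fix $p$ and $m$. Let
\[
K=1+p^2\Mat_m(\Z_p),
\]
and for $n\ge3$ let $K_n$ be its image in $\GL_m(\Z/p^n)$. The goal of this section is to construct cocycles on $K_n$ and to bound their orders from below.

\subsection{Forms on simplices}
Let $t_0,\dots,t_r$ be the barycentric coordinates on $\Delta^r$. Let $\cO=\Z_p\langle pt_1,\dots,pt_r\rangle$ be the $p$-adic completion of the polynomial ring in the variables $pt_i$. It contains $pt_0$. Let $\Omega^\bullet$ be the exterior algebra over $\cO$ on $d(pt_1),\dots,d(pt_r)$. These algebras are preserved by $d$ and by restriction to faces. For a multi-index $I$,
\[
\int_{\Delta^r}(pt)^I\,d(pt_1)\cdots d(pt_r)=\frac{p^{|I|+r}\,I!}{(|I|+r)!}\in\Z_p .
\]
So integration extends by continuity to a map $\Omega^r\to\Z_p$, and Stokes' theorem holds.

For a matrix $A$ of 1-forms, put $F=dA+A^2$ and $\cs(A)=\tr(3A\,dA+2A^3)$. We have the usual identities
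\begin{align}
d\,\cs(A)&=3\tr(F^2),\label{eq:dcs}\\
\cs(A+B)-\cs(A)&=\tr\big(6BF+3B\,dB+6AB^2+2B^3\big)+3\,d\tr(BA).\label{eq:variation}
\end{align}

\subsection{Connections from labellings}

\begin{defn}
A \emph{labelling} $g$ of a semisimplicial set assigns an element of $K$ to each edge. On a simplex with vertices $0,\dots,r$, we write $g_{ij}$ for the label of the edge from $i$ to $j>i$, and we set $g_{ii}=1$ and $g_{ji}=g_{ij}^{-1}$. The labelling is \emph{flat modulo $p^n$} if $g_{01}g_{12}\equiv g_{02}\pmod{p^n}$ on every 2-simplex.
\end{defn}

On each simplex define
\begin{equation}\label{eq:connection}
\nu_i=\sum_jt_jg_{ij},\qquad A_g=\sum_it_i\,\nu_i^{-1}d\nu_i .
\end{equation}
We have $\nu_i\in1+p\Mat_m(\cO)$ and $d\nu_i\in p\Mat_m(\Omega^1)$, so $A_g\in\Mat_m(\Omega^1)$. These forms are compatible with restriction to faces. We obtain a $\Z_p$-valued 3-cochain
\[
w_g(\sigma)=\int_\sigma\cs(A_g).
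\]

\begin{lem}\label{lem:closed}
Let $g$ be flat modulo $p^n$.
\begin{enumerate}
\item The cochain $w_g$ is a cocycle modulo $p^{2n-4}$.
\item If $g'\equiv g\pmod{p^n}$, then $w_{g'}$ and $w_g$ are cohomologous modulo $p^{2n-4}$.
\end{enumerate}
\end{lem}

\begin{proof}
On each simplex,
\begin{equation}\label{eq:defect}
\nu_i-g_{i0}\nu_0=\sum_jt_j\,(g_{ij}-g_{i0}g_{0j}).
\end{equation}
The right side lies in $p^{n-1}\Mat_m(\cO)$. Hence $\nu_i^{-1}d\nu_i\equiv\nu_0^{-1}d\nu_0$ modulo $p^{n-1}$, and $A_g\equiv\nu_0^{-1}d\nu_0$ modulo $p^{n-2}$. The connection $\nu_0^{-1}d\nu_0$ is flat, so the curvature $F$ of $A_g$ is divisible by $p^{n-2}$. Now (1) follows from \eqref{eq:dcs} and Stokes' theorem.

In (2), the difference $B=A_{g'}-A_g$ is divisible by $p^{n-2}$ for the same reason. By \eqref{eq:variation}, $w_{g'}-w_g$ is congruent modulo $p^{2n-4}$ to the coboundary of the 2-cochain $3\int\tr(BA_g)$.
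\end{proof}

\begin{defn}
Choose a set-theoretic section $s\colon K_n\to K$ with $s(1)=1$. It labels the nerve of $K_n$, and this labelling is flat modulo $p^n$. For $k\le2n-4$, define
\[
\alpha_{n,k}=p^{-k}w_s\in Z^3(K_n;\Q_p/\Z_p)\subset Z^3(K_n;\Q/\Z).
\]
\end{defn}

This cocycle is normalized, because on a degenerate 3-simplex the connection is pulled back from a 2-simplex.

\subsection{The order of the cocycle}
The tautological labelling of the nerve of $K$ is exactly flat. It gives an analytic cocycle $w\in Z^3(K;\Z_p)$, which is invariant under conjugation by $\GL_m(\Z_p)$. Apply Lemma~\ref{lem:closed}(2) to the tautological labelling and the labelling pulled back from $K_n$. The 2-cochain in its proof is continuous, so
\begin{equation}\label{eq:inflate}
[\alpha_{n,k}]\text{ inflates to }[p^{-k}w]\in\rmH^3(K;\Q_p/\Z_p).
\end{equation}
Here and below, the cohomology of profinite groups is continuous cohomology.

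\begin{lem}\label{lem:order}
Let $\Gamma'\subset K$ be a closed subgroup that is not virtually solvable. There is a constant $c$ such that, for all $k$, the class of $p^{-k}w$ in $\rmH^3(\Gamma';\Q_p/\Z_p)$ has order at least $p^{k-c}$.
\end{lem}

\begin{proof}
The Lie algebra $\mathfrak g\subset\mathfrak{gl}_m(\Q_p)$ of $\Gamma'$ is not solvable. For a small open subgroup of $\Gamma'$, Lazard's theorem identifies its cohomology over $\Q_p$ with $\rmH^*(\mathfrak g;\Q_p)$ \cite[V.2.4]{Lazard}. On analytic cocycles, this isomorphism is given by differentiating at the identity \cite[\S4]{HK}.

For a flat labelling, $A=\nu_0^{-1}d\nu_0$ and $\cs(A)=-\tr(A^3)$. On the simplex $(1+X_1,1+X_2,1+X_3)$ we have $A=\sum_{j=1}^3(X_1+\dots+X_j)\,dt_j$ to first order. Therefore
\[
w(1+X_1,1+X_2,1+X_3)=-\tfrac12\tr\big(X_1[X_2,X_3]\big)+(\text{terms of degree}\ge4).
\]
By Cartan's criterion, the invariant form $\tr(X_1[X_2,X_3])$ is nonzero on a Levi subalgebra of $\mathfrak g$. Invariant forms on a semisimple Lie algebra inject into its cohomology. Hence $[w]\neq0$ in $\rmH^3(\Gamma';\Q_p)$.

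The kernel of $\rmH^3(\Gamma';\Q_p)\to\rmH^3(\Gamma';\Q_p/\Z_p)$ is the image of $\rmH^3(\Gamma';\Z_p)$, which is a finitely generated $\Z_p$-module \cite{Lazard}. So this kernel contains $p^{-j}[w]$ only for $j$ bounded above, and the lemma follows.
\end{proof}

\section{Triviality of the Freed--Quinn line bundle}

\subsection{Chern--Simons invariants of a fixed 3-manifold}

\begin{prop}\label{prop:bounded}
Let $M$ be a closed connected oriented 3-manifold. There are $\epsilon\in(0,1]$ and integers $b\ge1$ and $c\ge4$, depending only on $M$, $m$ and $p$, with the following property. If $k\le(1+\epsilon)n-c$, then
\[
\langle\alpha_{n,k},\rho_*[M]\rangle\in\Q/\Z
\]
takes at most $b$ values as $\rho$ ranges over the homomorphisms $\pi_1M\to K_n$.
\end{prop}

\begin{proof}
Triangulate $M$ and order its vertices. Write a labelling as $g_e=1+p^2x_e$, and let $x$ denote the tuple of all entries of the matrices $x_e$. The constructions of \S\ref{sec:construct} make sense with coefficients in the Tate algebra $\Z_p\langle x\rangle$. They give a function
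\[
f(x)=\langle w_g,[M]\rangle\in\Z_p\langle x\rangle .
\]
Let $r_1,\dots,r_s\in\Z_p\langle x\rangle$ be the entries of the matrices $g_{01}g_{12}-g_{02}$, taken over all 2-simplices of $M$. Let $I\subset\Q_p\langle x\rangle$ be the ideal that they generate.

By \eqref{eq:defect}, the curvature $F$ on each simplex is a linear combination of the $r_j$, with coefficients that are matrices of forms. Since $M$ is closed, the exact term in \eqref{eq:variation} integrates to zero, and
\[
\frac{\partial f}{\partial x_i}=6\int_M\tr\Big(\frac{\partial A_g}{\partial x_i}\,F\Big)\in I .
\]

A homomorphism $\rho\colon\pi_1M\to K_n$ is induced by a simplicial map from $M$ to the nerve of $K_n$. Pulling back the labelling by the section gives a point $x$ with $r_j(x)\in p^n\Z_p$ for all $j$, and with $\langle\alpha_{n,k},\rho_*[M]\rangle=p^{-k}f(x)$ modulo $\Z_p$. The result now follows from Proposition~\ref{prop:gradient}.
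\end{proof}

\begin{cor}\label{cor:trivial}
There are $\epsilon\in(0,1]$ and integers $b\ge1$ and $c\ge4$, depending only on $m$ and $p$, such that $b!\,\alpha_{n,k}$ is Freed--Quinn trivial whenever $k\le(1+\epsilon)n-c$.
\end{cor}

\begin{proof}
Let $\Sigma$ have genus $m^2$, and apply Proposition~\ref{prop:bounded} to $M=S^1\times\Sigma$. By Lemma~\ref{lem:product}, for each $\rho\colon\pi_1\Sigma\to K_n$ the Freed--Quinn character of $\alpha_{n,k}$ is a homomorphism with at most $b$ values. It is therefore annihilated by $b!$.

The group $K$ is uniform of dimension $m^2$, so each subgroup of $K_n$ can be generated by $m^2$ elements \cite[Theorems~3.8 and~5.2]{DDMS}. Lemma~\ref{lem:genus} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Take $\epsilon,b,c$ as in Corollary~\ref{cor:trivial}, and put $k=\lfloor(1+\epsilon)n\rfloor-c$. Let $\Gamma'=\Gamma\cap K$, and let $G_n'\subset K_n$ be its image. For $n\ge3$, the subgroup $G_n'$ is normal in $G_n$, and its index $d=[\Gamma:\Gamma']$ does not depend on $n$. Define the $p$-primary class
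\[
\beta_n=\mathrm{cores}_{G_n'}^{G_n}\big(b!\,[\alpha_{n,k}]|_{G_n'}\big)\in\rmH^3(G_n;\Q/\Z).
\]
By Corollary~\ref{cor:trivial} and Proposition~\ref{prop:unramified}, the class being corestricted has unramified image. Hence so does $\beta_n$.

The restriction of $\beta_n$ to $G_n'$ is the sum of the $d$ conjugates of $b!\,[\alpha_{n,k}]|_{G_n'}$. By \eqref{eq:inflate} and the conjugation invariance of $w$, this sum inflates to
\[
d\cdot b!\cdot[p^{-k}w]\in\rmH^3(\Gamma';\Q_p/\Z_p).
\]
By Lemma~\ref{lem:order}, $\beta_n$ has order at least $p^{k-c_1}$, with $c_1$ independent of $n$.

The exponent of $G_n$ divides $p^{n-1}|\GL_m(\F_p)|$. By Proposition~\ref{prop:negligible}, a negligible multiple of $\beta_n$ has order at most $p^{n+c_2}$, with $c_2$ independent of $n$. So the image of $\beta_n$ in $\Hnr(G_n)$ has order at least $p^{k-n-c_1-c_2}$. This exceeds $p^{\epsilon n/2}$ for large $n$. Replacing $\epsilon$ by $\epsilon/2$ gives the theorem. \qed

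\section{Congruence quotients of the modular group}

In rank one, Poincar\'e duality supplies the cocycle, and elementary group theory replaces the gradient inequality. Throughout this section $p\ge5$ and $n\ge3$, and we write
\[
P=\PGL_2(\Z/p^n),\qquad S=\SL_2(\Z/p^n).
\]
The natural map $S\to P$ has kernel and cokernel of order 2.

\subsection{A class of large order}
The following argument is a profinite version of Browder's method for bounding exponents in group cohomology \cite{Browder}.

\begin{lem}\label{lem:large}
There is a class $\alpha\in\rmH^3(P;\Q_p/\Z_p)$ whose pullback to $S$ has order at least $p^{2n-2}$.
\end{lem}

\begin{proof}
Let $\Gamma=\PGL_2(\Z_p)$, and let $U$ be the kernel of $\Gamma\to P$. Since $p\ge5$, the group $\Gamma$ has no element of order $p$. It is therefore a Poincar\'e duality group of dimension 3 at $p$ \cite{Lazard,Serre}, and it is orientable because its adjoint representation has determinant 1. Consequently $\rmH^3(-;\Q_p/\Z_p)\cong\Q_p/\Z_p$ for all open subgroups, compatibly with corestriction. Restriction is then multiplication by the index. So the kernel $R$ of
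\[
\rmH^3(\Gamma;\Q_p/\Z_p)\to\rmH^3(U;\Q_p/\Z_p)
\]
is cyclic of order $p^{3n-2}$, the $p$-part of $|P|$.

The group $U$ is uniform with Lie lattice $p^n\mathfrak{sl}_2(\Z_p)$, so its abelianization is $(\Z/p^n)^3$. Hence $p^n$ annihilates $\rmH^1(U;\Q_p/\Z_p)$. The group $\rmH^2(U;\Q_p/\Z_p)$ is dual to $\rmH^1(U;\Z_p)$, and so it vanishes. In the Hochschild--Serre spectral sequence for $U\subset\Gamma$, we therefore have $E_2^{1,2}=0$ and $p^nE_2^{2,1}=0$. It follows that $p^nR$ lies in the image of inflation from $P$.

Choose $\alpha$ inflating to a generator of $p^nR$, which has order $p^{2n-2}$. The map $\SL_2(\Z_p)\to\Gamma$ has kernel and cokernel of order 2, so it is injective on $p$-primary cohomology. Thus the pullback of $\alpha$ to $S$ has order at least $p^{2n-2}$.
\end{proof}

\subsection{Computing the Freed--Quinn characters}

\begin{lem}\label{lem:schur}
Let $q$ be a power of $p$. Suppose that a finite $p$-group $C$ has an abelian normal subgroup $A$ of exponent dividing $q$, with $C/A$ cyclic. Then $q$ annihilates $\rmH_2(C;\Z)$.
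\end{lem}

\begin{proof}
Let $\tilde C$ be a Schur cover with kernel $Z=\rmH_2(C;\Z)$, and let $\tilde A$ be the preimage of $A$. For $x,y\in\tilde A$, both $[x,y]$ and $x^q$ lie in the central subgroup $Z$. Hence $[x,y]^q=[x^q,y]=1$. As $q$ is odd, $x\mapsto x^q$ is a homomorphism $\tilde A\to Z$.

This homomorphism is invariant under conjugation by $\tilde C$, so it kills $[\tilde C,\tilde A]$. Since $\tilde C/\tilde A$ is cyclic, $[\tilde C,\tilde A]=[\tilde C,\tilde C]$, and this subgroup contains $Z$.
\end{proof}

\begin{prop}\label{prop:rankone}
For every $\alpha\in\rmH^3(P;\Q_p/\Z_p)$, the class $p^{\lfloor n/2\rfloor}\alpha$ is Freed--Quinn trivial.
\end{prop}

\begin{proof}
The characters $\chi_\rho$ of $\alpha$ take values in $\Q_p/\Z_p$, so it suffices to evaluate them on elements $g\ne1$ of $p$-power order. Lift $g$ to an element $\tilde g\in S$ of $p$-power order, and write $\tilde g=1+p^jX$ with $0\le j<n$ and $X\not\equiv0\pmod p$. Modulo $p$, the matrix $X$ is nilpotent if $j=0$ and traceless if $j>0$. In either case it is not scalar.

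If $j\ge n/2$, then the order of $g$ divides $p^{n-j}$, which divides $p^{\lfloor n/2\rfloor}$. Since $\chi_\rho$ is a homomorphism, $p^{\lfloor n/2\rfloor}\chi_\rho(g)=0$.

Now suppose that $j<n/2$. A matrix $h\in\GL_2(\Z/p^n)$ centralizes $g$ in $P$ when $h\tilde gh^{-1}=\lambda\tilde g$ for a scalar $\lambda$. Taking determinants gives $\lambda=\pm1$, and $\lambda=1$ because $\tilde g$ has odd order. So the condition is that $h$ commutes with $X$ modulo $p^{n-j}$. As $X$ is not scalar modulo $p$, this means that $h$ is a polynomial in $X$ modulo $p^{n-j}$.

Let $A$ be the kernel of $P\to\PGL_2(\Z/p^{n-j})$. It is abelian of exponent $p^j$, because $2(n-j)\ge n$. Lifting $X$ to $\Z_p$, we find that $A\subset Z_P(g)$ and that $Z_P(g)/A$ is a quotient of
\[
T=\Z_p[X]^\times/\Z_p^\times\subset\PGL_2(\Z_p).
\]
The group $T$ is abelian, has dimension one, and has no $p$-torsion. So its pro-$p$ Sylow subgroup is $\Z_p$. Lemma~\ref{lem:schur} therefore applies to a Sylow $p$-subgroup of $Z_P(g)$, with $q=p^j$. It follows that $p^j[\theta_g]=0$, and hence $p^{\lfloor n/2\rfloor}\chi_\rho(g)=0$.
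\end{proof}

\subsection{Nonrationality}

\begin{lem}\label{lem:negS}
Every $p$-primary negligible class in $\rmH^3(S;\Q/\Z)$ is annihilated by $p^{n-1}$.
\end{lem}

\begin{proof}
Choose $\ell>0$ congruent to $1+p^{n-1}$ modulo $p^n$, and to $1$ modulo the prime-to-$p$ part of $|S|$. Then $p^{n-1}$ exactly divides $\ell^2-1$. By Proposition~\ref{prop:negligible}, it suffices to show that $g^\ell$ is conjugate to $g$ for each $g\in S$.

Write $g=g'u$ with commuting factors, where $g'$ has order prime to $p$ and $u=1+Y$ has $p$-power order. Then $Y^2\equiv0\pmod p$. Since $p\ge5$, the binomial theorem gives $u^p\equiv1+pY\pmod{p^2}$, and by induction $u^{p^{n-1}}=1+p^{n-1}Y$ in $S$. Hence
\[
g^\ell=g'u(1+p^{n-1}Y)=g'(u+p^{n-1}Y).
\]
If $Y\equiv0\pmod p$, this equals $g$. Otherwise $g'$ commutes modulo $p$ with a nontrivial unipotent matrix, which forces $g'=\pm1$. Choose a traceless matrix $H$ with $[H,Y]\equiv Y\pmod p$. Conjugation by $1+p^{n-1}H\in S$ then carries $g$ to $g^\ell$.
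\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modular}]
By the Chinese remainder theorem, the map $S\to P$ factors through each of the four groups $G$. Take $\alpha$ as in Lemma~\ref{lem:large}, and let $\beta$ be the pullback of $p^{\lfloor n/2\rfloor}\alpha$ to $G$. By Propositions~\ref{prop:rankone} and~\ref{prop:unramified}, the image of $\beta$ lies in $\Hnr(G)$.

Suppose that $p^i\beta$ is negligible. Then so is its pullback to $S$, and Lemmas~\ref{lem:large} and~\ref{lem:negS} give
\[
i+\lfloor n/2\rfloor+(n-1)\ge2n-2 .
\]
That is, $i\ge\lceil n/2\rceil-1$. So the image of $\beta$ has order divisible by $p^{\lceil n/2\rceil-1}$.
\end{proof}

\begin{rmk}\label{rmk:sharp}
For $n\le2$, a Sylow $p$-subgroup of $\SL_2(\Z/p^n)$ has order at most $p^4$, so its field of invariants is rational by Chu and Kang \cite{CK}. By restriction and corestriction, the $p$-primary part of $\Hnr(\SL_2(\Z/p^n))$ vanishes. We do not decide whether $\C(\SL_2(\Z/p^n))$ is rational for $n\le2$.
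\end{rmk}

\appendix
\section{A $p$-adic gradient inequality}

We prove the form of the \L ojasiewicz inequality used in Proposition~\ref{prop:bounded}. The method, which tests integral dependence on a normalized blow-up, is that of Lejeune-Jalabert and Teissier \cite{LT}. Write $v$ for the valuation on $\overline\Q_p$ with $v(p)=1$.

\begin{prop}\label{prop:gradient}
Let $R=\Q_p\langle x_1,\dots,x_d\rangle$, and let $I=(r_1,\dots,r_s)$ be a nonzero proper ideal. Suppose that $f\in R$ satisfies $\partial f/\partial x_i\in I$ for all $i$. Then there are constants $\epsilon>0$, $b$ and $c$ such that, for all integers $n$ and $k\le(1+\epsilon)n-c$, the set
\[
\{f(x)\mid x\in\Z_p^d,\ r_j(x)\in p^n\Z_p\text{ for all }j\}
\]
meets at most $b$ cosets of $p^k\Z_p$ in $\Q_p$.
\end{prop}

The ideal in Proposition~\ref{prop:bounded} is nonzero, and it is proper because the trivial labelling is flat.

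\begin{proof}
The ring $R$ is a regular excellent Jacobson domain. Let $Y\to\operatorname{Spec}R$ be the normalized blow-up of $I$, and write the divisor of $I\cO_Y$ as a finite sum $\sum_Ea_EE$. An element $u\in R$ is integral over $I^j$ if and only if $\operatorname{ord}_E(u)\ge ja_E$ for all $E$ \cite[Chapter~10]{HS}.

Fix $E$. Choose a closed point $y\in E$ that lies on no other component, and at which both $Y$ and $E$ are regular. The completed local ring is
\[
\hat\cO_y=L[[\pi,u_2,u_3,\dots]],
\]
where $L/\Q_p$ is finite, $\pi$ is an equation for $E$, and $I\hat\cO_y=(\pi^{a_E})$.

Let $D$ be the partial derivative with respect to $\pi$ or one of the $u_i$. For $h\in R$, we have $Dh=\sum_i(\partial h/\partial x_i)Dx_i$. Indeed, this holds for polynomials, which are dense in $R$ for the adic topology at the image of $y$, and both sides are continuous. Hence $Df\in(\pi^{a_E})$.

Expand $f=\sum_jf_j(u)\pi^j$. The derivatives in the $u_i$ show that $f_0$ is a constant $\lambda_E\in L$. The derivative in $\pi$ shows that $f_1=\dots=f_{a_E}=0$, since $L$ has characteristic zero. Thus
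\[
f-\lambda_E\in(\pi^{a_E+1}).
\]

Let $\Phi\in\Q_p[T]$ be a monic separable polynomial vanishing at all the $\lambda_E$, and let $a=\max_Ea_E$. For every $E$,
\[
\operatorname{ord}_E\big(\Phi(f)^a\big)\ge a(a_E+1)\ge(a+1)a_E .
\]
So $u=\Phi(f)^a$ satisfies an equation $u^N+e_1u^{N-1}+\dots+e_N=0$ with $e_i\in I^{(a+1)i}$.

Elements of $R$ are bounded on $\Z_p^d$. At a point $x$ as in the statement, we therefore have $v(e_i(x))\ge(a+1)in-c_1$, for a constant $c_1\ge0$ independent of $x$ and $n$. The equation then gives $v(u(x))\ge(a+1)n-c_1$, and so
\[
v\big(\Phi(f(x))\big)\ge(1+1/a)n-c_1 .
\]

Let $\lambda$ be a root of $\Phi$ nearest to $f(x)$. Every other root $\lambda'$ satisfies $v(f(x)-\lambda')\le v(\lambda-\lambda')$, and the right side is bounded because $\Phi$ is separable. Hence $v(f(x)-\lambda)\ge(1+1/a)n-c$ for a constant $c$. Two values of $f$ with the same nearest root are then congruent modulo $p^k$. The proposition follows with $\epsilon=1/a$ and $b=\deg\Phi$.
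\end{proof}

\end{document}
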